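\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ob}{\mathsf{b}}
\newcommand{\oc}{\mathsf{c}}
\newcommand{\og}{\mathsf{g}}
\newcommand{\om}{\mathsf{m}}
\newcommand{\on}{\mathsf{n}}
\newcommand{\os}{\mathsf{s}}
\newcommand{\HS}{\mathrm{HS}}
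\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Large Boson Systems beyond the Ehrenfest Time]{Dynamics of Large Boson Systems beyond the Ehrenfest Time and a Derivation of the Truncated Wigner Approximation in $\rr^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\rr^3$ with pair interaction $N^{3\beta-1}v(N^\beta x)$, where $0\le\beta<1$ and $v$ may have either sign. The initial state is factorized. If the mean-field solution has Lyapunov exponent $\lambda>0$, quantum fluctuations become macroscopic at the Ehrenfest time $\frac{1}{2\lambda}\log N$. We prove that up to the later time $(\frac1{2\lambda}+\kappa)\log N$ all marginals are given, in trace norm and with a polynomial rate, by an ensemble of mean-field solutions with Gaussian noise in the initial datum. The only other error is the weight of the solutions whose kinetic energy becomes large. This justifies the truncated Wigner approximation of the physics literature. As a consequence, a condensate prepared in any linearly unstable standing wave fragments, at a time which we determine up to $O(1)$. For the ground state soliton of the focusing cubic NLS and $\frac14<\beta<1$, we show that after an explicit random delay the gas follows a scattering solution with probability $\frac12$, and a collapsing solution, up to its blow-up time, with probability $\frac12$.
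\end{abstract}

\maketitle

\section{Introduction}
A gas of bosonic atoms that is cooled far enough forms a Bose--Einstein condensate (BEC), in which almost all particles share one wave function. When the atoms attract each other the condensate can be dynamically unstable, and its collapse has been observed in the laboratory \cite{Don}. An instability amplifies every disturbance, including the quantum fluctuations that no preparation can remove. After some time, therefore, one wave function no longer describes the gas. This article determines what describes it instead.

The mathematical theory has dealt with the stage before this happens. It goes back to Hepp and to Ginibre and Velo \cite{Hepp,GV} for mean-field interactions, and to Erd\H os, Schlein and Yau \cite{ESY} for short range repulsion. The setting is the Schr\"odinger equation
\begin{equation}\label{HN}
i\partial_t\Psi_N=H_N\Psi_N,\qquad H_N=\sum_{j=1}^N\big(-\Delta_{x_j}+V(x_j)\big)+\frac1N\sum_{i<j}v_N(x_i-x_j),
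\end{equation}
with $v_N(x)=N^{3\beta}v(N^\beta x)$ and $\Psi_N(0)=\phi_0^{\otimes N}$. Let $\gamma_N^{(\ell)}(t)$ be the $\ell$-particle marginal of $\Psi_N(t)$, normalized to have trace one. For $\psi\neq0$ put
\[
[\psi]^{(\ell)}=\|\psi\|^{-2\ell}\,|\psi\ra\la\psi|^{\otimes\ell}.
\]
A derivation of the mean-field dynamics shows that $\gamma_N^{(\ell)}(t)\to[\phi(t)]^{(\ell)}$, where $\phi$ solves a Hartree equation or a cubic nonlinear Schr\"odinger equation (NLS).

How long does this remain true, and what comes afterwards? The fluctuations around $\phi_0$ have relative size $N^{-1/2}$. If the mean-field flow amplifies perturbations like $e^{\lambda t}$, they reach size one at the \emph{Ehrenfest time}
\begin{equation}\label{TN}
T_N=\frac{\log N}{2\lambda}.
\end{equation}
Physicists expect complete condensation to be lost on this time scale \cite{CD,AV,HW}. To go further they add half a quantum of Gaussian noise per mode to $\sqrt N\phi_0$, solve the mean-field equation for each sample, and average. This \emph{truncated Wigner approximation} is a standard tool for simulating unstable condensates \cite{Steel,SLC,Pol}. To our knowledge, neither the loss of condensation at $T_N$ nor the validity of the approximation at that time has been proved for \eqref{HN}, even for $\beta=0$. We prove both.

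There are two main obstacles. Near $T_N$ the number of excitations is of order $N$, so the cubic and quartic terms of the fluctuation Hamiltonian are not small. Moreover, if $v$ is attractive and $\beta>0$, about $N^{1-\beta}$ particles suffice to form a collapsed cluster, so the energy gives no control. We avoid both by never letting the number of excitations become large. After each unit of time we expand the state in coherent states of the finitely many modes that have been noticeably squeezed, and we absorb each displacement into the condensate. The state becomes a superposition of condensates, each with few excitations, whose wave functions solve the mean-field equation up to small jumps. The coefficients of this superposition have total size $e^{C\log^2N}$, which is affordable because each step has an error $e^{-cN^\delta}$. Only the earliest fluctuations are amplified enough to affect the outcome, and their law is Gaussian.

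\section{Earlier Work and Main Statements}
\subsection{Background and Earlier Work}
Throughout, $0\le\beta<1$ and $N$ is large. The potential $V\in C_c^\infty(\rr^3)$ is real and may vanish. The function $v$ is real, even, bounded and compactly supported. It may depend on $N$, provided $\|v\|_\infty$ and the support of $v$ stay bounded. Inner products are linear in the second variable, and $\|\cdot\|$ denotes Hilbert space and operator norms.

Let $\cF$ be the bosonic Fock space over $L^2(\rr^3)$, with vacuum $\Omega$, fields $a_x,a_x^*$ and number operator $\cN$. We write $a(f)=\int\bar fa_x\,dx$, $\cF^{\le n}=\one(\cN\le n)\cF$ and $\cP_N=\one(\cN=N)$. For a closed subspace $E\subset L^2$, we denote by $P_E$ the orthogonal projection and set $\cN_E=d\Gamma(P_E)$. The operator
\[
\cH=d\Gamma(-\Delta+V)+\frac1{2N}\iint v_N(x-y)\,a_x^*a_y^*a_xa_y\,dxdy
\]
commutes with $\cN$ and equals $H_N$ on the $N$th sector. The Weyl operators $W(f)=e^{a^*(f)-a(f)}$ satisfy $W(f)^*a_xW(f)=a_x+f(x)$ and $W(f)W(g)=e^{-i\im\la f,g\ra}W(f+g)$. For $\|\phi_0\|=1$,
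\begin{equation}\label{proj}
\Psi_N(t)=d_N\cP_Ne^{-it\cH}W(\sqrt N\phi_0)\Omega,\qquad d_N^2=\frac{N!\,e^N}{N^N}=\sqrt{2\pi N}\,\big(1+O(N^{-1})\big).
\end{equation}

The zero-energy scattering equation for $v_N/N$ reads
\[
f_N=1-w_N/N,\qquad w_N=(8\pi|x|)^{-1}*(v_Nf_N).
\]
For $j=1,2$ we have $|x|^{-j}*|v_N|\le C\min(N^{j\beta},|x|^{-j})$. Hence a Neumann series in $L^\infty$ gives a real, even solution with
\begin{equation}\label{scat}
-2\Delta w_N=v_Nf_N,\quad \|f_N-1\|_\infty\le CN^{\beta-1},\quad |w_N|\le\frac C{|x|},\quad|\nabla w_N|\le\frac C{|x|^2}.
\end{equation}
The scattering length of $v_N/N$ is $\mathfrak a_N/N$, where $8\pi\mathfrak a_N=\int v_Nf_N=\int v+O(N^{\beta-1})$. The \emph{effective equation} is
\begin{equation}\label{eff}
i\partial_tu=(-\Delta+V)u+(\mu*|u|^2)u,
\end{equation}
and we allow any of the following choices of $\mu$:
\begin{enumerate}[(i)]
\item $\mu=v_Nf_N$, for $0\le\beta<1$;
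\item $\mu=v_N$, for $0\le\beta<\frac12$;
\item $\mu=8\pi\mathfrak a_N\delta_0$, for $\frac14<\beta<1$;
\item $\mu=(\int v)\delta_0$, for $\frac14<\beta<\frac12$.
\end{enumerate}
The last two give the cubic NLS. In each case $\mu$ is a real even measure whose support and total variation are bounded uniformly in $N$. By evenness, $|\widehat{v_Nf_N}(\xi)-8\pi\mathfrak a_N|\le CN^{-2\beta}|\xi|^2$. We can therefore fix $\sigma\in(0,\frac{1-\beta}4]$ such that
\begin{equation}\label{sigma}
\sqrt N\,\|(v_Nf_N-\mu)*F\|+\|(v_N-\mu)*F\|\le CN^{-\sigma}\|F\|_{H^2}.
\end{equation}

Given a solution $u$ of \eqref{eff} and measures $\mu_1,\mu_2$, consider the real-linear equation
\begin{equation}\label{lin}
\begin{gathered}
i\partial_th=\og h+\om\bar h,\qquad\og=-\Delta+\ob,\\
\ob h=(V+\mu_1*|u|^2)h+u\,\mu_1*(\bar uh),\qquad\om h=u\,\mu_2*(uh).
\end{gathered}
\end{equation}
For $\mu_1=\mu_2=\mu$ this is the linearization of \eqref{eff}, and we call its propagator $\Theta(t,t')$. For $\mu_1=v_N$ and $\mu_2=v_Nf_N$ we call the propagator $\Theta_B(t,t')$. Both preserve $\im\la\cdot,\cdot\ra$. If $\dagger$ denotes the adjoint for $\re\la\cdot,\cdot\ra$, this means $\Theta^\dagger=-i\Theta^{-1}i$, and likewise for $\Theta_B$. Gauge invariance gives
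\begin{equation}\label{gauge}
\Theta(t,0)\,iu(0)=iu(t),\qquad\Theta(t,0)^\dagger u(t)=u(0).
\end{equation}
Write $\Theta_Bh=\oc h+\os\bar h$ with complex-linear operators $\oc,\os$. With bars and $T$ denoting conjugation and transposition of kernels,
\begin{equation}\label{ccr}
\oc\oc^*=1+\os\os^*,\qquad\Theta_B^{-1}h=\oc^*h-\os^T\bar h .
\end{equation}
The Bogoliubov Hamiltonian
\[
\mathbb H(t)=d\Gamma(\og)+\frac12\iint\big(\om(x,y)a_x^*a_y^*+\text{h.c.}\big)dxdy\qquad(\mu_1=v_N,\ \mu_2=v_Nf_N)
\]
generates unitaries $\cU_t$, with $\cU_0=1$, that implement $\Theta_B(t,0)$:
\begin{equation}\label{bog}
\cU_t^*a_x\,\cU_t=(\oc a)_x+(\os a^*)_x .
\end{equation}
For fixed $N$, all terms of our Hamiltonians other than $d\Gamma(-\Delta)$ are bounded by powers of $\cN+1$, and all propagators preserve the domains of these powers. The computations below are thus justified as in \cite{GV}, in the interaction picture of $d\Gamma(-\Delta)$.

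We now recall what is known. For $\beta=0$, coherent states give error bounds for the mean-field approximation that grow exponentially in time \cite{RS}; see \cite{GRD} for exponential concentration of the number of excitations. Norm approximations based on pair excitations were developed in \cite{GMM,GM,Kuz,NN}. For $v\ge0$ they were extended to $\beta<1$ in \cite{BCS,BNNS} and to $\beta=1$ in \cite{COS}. Better dependence on time is known when the effective solution disperses \cite{GM,DL} or is a stable stationary state \cite{BBM}. Attractive interactions are treated in \cite{Pickl,Chong} in three dimensions, and in \cite{BDN} in two dimensions. Our starting point is the following result.

\begin{theorem}[Chong \cite{Chong}]\label{chong}
Let $V=0$, $v\in C_c^\infty$, $v\le0$ and $0<\beta<\frac13$. Let $\phi_0$ be normalized, belong to $W^{m,1}$ for a large $m$, and be small in $\dot H^{1/2}$. If $\phi$ solves the cubic NLS with coupling $\int v$, then for some $c>0$
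\[
\Tr\big|\gamma_N^{(1)}(t)-[\phi(t)]^{(1)}\big|\le C(1+t)\log^4(2+t)\,N^{-c}.
\]
\end{theorem}

Chong also proves a Fock space norm approximation for $\beta<\frac12$. He notes that for $\beta<\frac16$ the smallness assumption can be relaxed to data below the soliton threshold. The soliton itself is excluded.

In all these results the gas remains a single condensate for as long as the estimates are meaningful. Much more is known in finitely many degrees of freedom, where $1/N$ plays the role of $\hbar$. See \cite{CR,HJ,BR} for propagation on logarithmic time scales, and \cite{SVT,Tab} for the spreading of wave packets along unstable manifolds. For classical particles, the failure of the mean-field limit near unstable equilibria at times of order $\log N$ is shown in \cite{HN}.

\subsection{Main Statements}
Let $\lambda>0$ and define $T_N$ by \eqref{TN}. Let $\phi$ be the solution of \eqref{eff} with datum $\phi_0$, where $\|\phi_0\|=1$. The datum may depend on $N$. We assume that $\phi$ exists on $[0,T_N]$ and that, with $R_0$ independent of $N$,
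\begin{subequations}\label{A}
\begin{gather}
\|x\phi_0\|+\sup_{0\le t\le T_N}\|\phi(t)\|_{H^4}\le R_0,\label{A1}\\
\sup_{0\le t'\le t\le T_N}e^{-\lambda(t-t')}\|\Theta(t,t')\|_{L^2\to L^2}\le N^{o(1)}.\label{A2}
\end{gather}
\end{subequations}

Let $(e_j)$ be the Hermite functions, ordered by energy, and let $\Pi_J$ project onto the first $J$ of them. Let $\zeta=\sum_j\zeta_je_j$ be white noise, where the $\zeta_j$ are independent rotation invariant complex Gaussians with $\EE|\zeta_j|^2=\frac12$. Since the particle number is fixed, we remove the component along $\phi_0$. For $\alpha>0$ set
\[
\zeta^\perp=\zeta-\la\phi_0,\zeta\ra\phi_0,\qquad\Pi=\Pi_{\lfloor N^\alpha\rfloor},\qquad\eta=\Pi\zeta^\perp .
\]
We denote by $\phi^\omega$ the solution of \eqref{eff} with the random datum
\[
\phi^\omega(0)=\phi_0+N^{-1/2}\eta .
\]

\begin{theorem}[Truncated Wigner approximation]\label{main}
Assume \eqref{A}. There is $\alpha_0>0$ such that for every $\alpha\in(0,\alpha_0]$ and every $R>0$ there is $\kappa>0$ with the following property. Let $G_t$ be the event that $\phi^\omega$ exists on $[0,t]$ and satisfies $\|\phi^\omega\|_{H^1}\le R$ there. Then for every $\ell\ge1$, uniformly in $0\le t\le T_N+\kappa\log N$,
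\begin{equation}\label{twa}
\Tr\Big|\gamma_N^{(\ell)}(t)-\EE\Big(\one_{G_t}[\phi^\omega(t)]^{(\ell)}\Big)\Big|\le\PP(G_t^c)+CN^{-\kappa}.
\end{equation}
If $\beta=0$ or $\mu\ge0$, then $\one_{G_t}$ and $\PP(G_t^c)$ can be omitted.
\end{theorem}

\begin{remark}
The operator inside the absolute value in \eqref{twa} has trace $\PP(G_t^c)$. So the estimate says that its negative part has trace $O(N^{-\kappa})$. In this sense the samples that have not collapsed are present in the gas with their full weight.
\end{remark}

\begin{remark}
Condition \eqref{A2} is only an upper bound and requires no hyperbolic splitting. Suppose that \eqref{eff} is independent of $N$ and has an ergodic invariant probability measure carried by normalized solutions that obey \eqref{A1}. Then \eqref{A2} holds for almost every $\phi_0$, with any $\lambda>0$ that is at least the top Lyapunov exponent. Indeed, $C_\varepsilon(\phi_0)=\sup_te^{-(\lambda+\varepsilon)t}\|\Theta(t,0)\|$ is finite by Kingman's theorem, and $\log C_\varepsilon(\phi(t))=o(t)$ by Birkhoff's theorem. Chaotic solutions are therefore allowed.
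\end{remark}

For standing waves the ensemble can be computed. Assume that \eqref{eff} does not depend on $N$. For fixed $v$ this is so in case (iv), and in case (ii) with $\beta=0$. In case (iii) with $\int v\ne0$ it can be arranged by multiplying $v$ by a factor $1+O(N^{\beta-1})$.

Let $\phi(t)=e^{-i\varpi t}\phi_0$ be a solution with $\|\phi_0\|=1$, $\phi_0\in H^4$ and $x\phi_0\in L^2$. Then $\Theta(t,0)=e^{-i\varpi t}e^{t\cL}$ for a real-linear generator $\cL$. We call $\phi$ \emph{linearly unstable} if the complexification of $\cL$ has an eigenvalue with positive real part. In that case there are finitely many eigenvalues of maximal real part $\lambda$, each of finite multiplicity (see Section \ref{sec:app}). Let $P_+$ be their spectral projection and let $m+1$ be the size of their largest Jordan block.

If $P_+$ has rank one, its range is spanned by an eigenvector $Y$. For each $a\in\rr$ there is then a unique solution $U_a$ of \eqref{eff}, with maximal interval $(-\infty,T^+(a))$, such that
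\begin{equation}\label{Ua}
\big\|e^{i\varpi t}U_a(t)-\phi_0-ae^{\lambda t}Y\big\|_{H^4}=O(e^{2\lambda t})\qquad\text{as }t\to-\infty .
\end{equation}
We normalize $Y$ so that $P_+\zeta^\perp=ZY$ with a standard real Gaussian $Z$.

\begin{theorem}[Lifetime of an unstable condensate]\label{life}
Let $\phi$ be a linearly unstable standing wave as above, and put $t_N=T_N-\frac m\lambda\log\log N$.
\begin{enumerate}[(a)]
\item The condensate survives until $t_N$:
\[
\lim_{s\to-\infty}\ \limsup_{N\to\infty}\ \sup_{0\le t\le t_N+s}\Tr\big|\gamma_N^{(1)}(t)-[\phi_0]^{(1)}\big|=0 .
\]
\item For every $s\in\rr$ we have $\limsup_{N\to\infty}\|\gamma_N^{(1)}(t_N+s)\|<1$. Thus at time $t_N+s$ there is no complete BEC in any one-particle state.
\item If $P_+$ has rank one, then for all $s\in\rr$ and $\ell\ge1$,
\[
\lim_{N\to\infty}\Tr\Big|\gamma_N^{(\ell)}(T_N+s)-\EE\Big(\one_{s<T^+(Z)}[U_Z(s)]^{(\ell)}\Big)\Big|=\PP\big(T^+(Z)\le s\big).
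\]
In particular, the marginals converge in trace norm if $U_{\pm1}$ are global.
\end{enumerate}
\end{theorem}

Finally, let $V=0$, $\int v<0$ and $\frac14<\beta<1$. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. A change of the units of length and time replaces $v$ by $b^{-2}v(\cdot/b)$, which multiplies $\mathfrak a_N$ and $\int v$ by $b$. We choose the units so that $\mu=-\|Q\|^2\delta_0$ in case (iii) or (iv). Then $e^{it}Q/\|Q\|$ solves \eqref{eff}.

\begin{theorem}[Fate of the soliton]\label{soliton}
Let $\phi_0=Q/\|Q\|$ and let $\lambda$ be the positive eigenvalue of $\cL$. There are two solutions $Q^\pm$ of $i\partial_tu=-\Delta u-|u|^2u$ that converge to $e^{it}Q$ as $t\to-\infty$, such that $Q^-$ scatters as $t\to+\infty$, $Q^+$ blows up at a finite time $t_*$, and the following holds. With $\tau=\lambda^{-1}\log|Z|$, for all $s\in\rr$ and $\ell\ge1$,
\begin{multline*}
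\lim_{N\to\infty}\Tr\Big|\gamma_N^{(\ell)}(T_N+s)-\frac12\EE\,[Q^-(s+\tau)]^{(\ell)}-\frac12\EE\Big(\one_{s+\tau<t_*}[Q^+(s+\tau)]^{(\ell)}\Big)\Big|\\
=\frac12\PP(s+\tau\ge t_*).
\end{multline*}
\end{theorem}

\begin{remark}
Up to symmetries, $Q^\pm$ are the threshold solutions of Duyckaerts and Roudenko \cite{DR}. A delay of the same form occurs for diffusions leaving an unstable equilibrium \cite{Bak}. Here the evolution is unitary and the randomness is purely quantum. By Theorem \ref{life}(b), the estimate of Theorem \ref{chong} is false for the soliton when $\frac14<\beta<\frac13$, although the NLS solution is smooth and periodic in time.
\end{remark}

\begin{remark}
We do not treat $\beta=1$, and we do not describe a collapsing branch after its blow-up time. The constant $\kappa$ is not optimized.
\end{remark}

\begin{remark}
Several tools come from earlier work. The correlation kernel of Section \ref{sec:pair} is that of \cite{BdOS,BCS}. Strichartz estimates in Fock space are used in \cite{GM,Kuz,Chong}, and iterated Duhamel expansions in \cite{BPPS}. The factorization of the interaction follows Kato's theory of smooth perturbations, as applied to many particles in \cite{IO}. Anti-Wick quantization on finite-dimensional subspaces is used for mean-field limits in \cite{AN}. The main new step is the repeated re-centering in Proposition \ref{shadow}.
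\end{remark}

\section{Estimates for the Effective Equation}
Constants $C,c>0$ may depend on $v,V,\beta$ and on the parameters fixed in each statement, but never on $N$. We write $\la t\ra=(1+|t|^2)^{1/2}$, and $O(N^{-\infty})$ for a quantity smaller than every power of $N$.

Convolution with $\mu$ is bounded on every $L^p$, uniformly in $N$. The usual $H^1$ theory of the cubic NLS \cite[Chapter 3]{Tao} therefore applies to \eqref{eff} with uniform constants. If $u,u_1,u_2$ are solutions bounded by $R$ in $H^1$ on $[t',t]$, it gives, with $C=C(R)$,
\begin{equation}\label{std}
\begin{gathered}
\int_{t'}^t\|u\|_\infty^2\le C(t-t'+1),\qquad\|u(t)\|_{H^4}\le e^{C(t-t'+1)}\|u(t')\|_{H^4},\\
\|u_1(t)-u_2(t)\|_{H^1}\le e^{C(t-t'+1)}\|u_1(t')-u_2(t')\|_{H^1}.
\end{gathered}
\end{equation}
We also use that $H^2$ functions are multipliers on $H^j$ for $|j|\le2$, and that $H^4$ functions are multipliers on $H^j$ for $|j|\le4$.

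\subsection{The Linearized Flow}
\begin{prop}\label{smooth}
Let $u$ solve \eqref{eff} with $\|u\|_{H^4}\le R$ on $[t',t]$. Put $\Theta=\Theta(t,t')$ and $\Theta_B=\Theta_B(t,t')$.
\begin{enumerate}[(a)]
\item For $0\le j\le4$, the operators $\Theta^{\pm1}$ and $\Theta_B^{\pm1}$ have norm at most $e^{C(t-t')}$ on $H^j$. Moreover,
\[
\|(\Theta_B-\Theta)f\|+\|(\Theta_B-\Theta)^\dagger f\|\le CN^{-\sigma}e^{C(t-t')}\|f\|_{H^2}.
\]
\item For $0\le j\le3$, we have $\|\os\os^*\|_{H^j\to H^{j+1}}\le Ce^{C(t-t')}$.
\item $\|\Theta f\|_{H^4}\le C\la t-t'\ra^{20}\big(\|f\|_{H^4}+\sup_{t'\le\tau\le t}\|\Theta(\tau,t')f\|\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
The operators $\ob$ and $\om$ are bounded on $H^j$, which gives the first claim. By \eqref{sigma}, the generators of $\Theta$ and $\Theta_B$ differ by $O(N^{-\sigma})$ as maps $H^2\to L^2$. Duhamel's formula then bounds $\Theta_B^{\pm1}-\Theta^{\pm1}$, and (a) follows from $\Theta^\dagger=-i\Theta^{-1}i$.

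For either choice of $\mu_1,\mu_2$, let $\mathsf u(t,t')$ be the unitary propagator of $\og$. By the Leibniz rule, $[\partial^\gamma,\ob]$ maps $H^{|\gamma|-1}$ to $L^2$ for $1\le|\gamma|\le4$. Since $\og$ is self-adjoint, induction on $j$ gives $\|\mathsf u(t,t')\|_{H^j\to H^j}\le C\la t-t'\ra^j$ for $j\le4$.

If $h$ solves \eqref{lin} and $\on(t)$ is any complex-linear operator, then $h'=h-\on\bar h$ satisfies
\begin{equation}\label{nf}
i\partial_th'=\og h'+(\og\on+\on\bar\og+\om-i\partial_t\on)\bar h+\on\bar\om h .
\end{equation}
Take $\on=-\frac12D^{-1}\om$ with $D=1-\Delta$, so that $D\on+\on D+\om=\frac12D^{-1}[D,\om]$. Let $0\le j\le3$. The commutator $[D,u]=-(\Delta u)-2\nabla u\cdot\nabla$ maps $H^j$ to $H^{j-1}$, and hence so does $[D,\om]$. Since $\|\partial_tu\|_{H^2}\le C$, the operator $\partial_t\om$ is bounded on $H^{\min(j,2)}$. Thus $\on\bar h$ and the last two terms of \eqref{nf} are $O(\|h\|_{H^j})$ in $H^{j+1}$. Duhamel's formula yields
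\begin{equation}\label{gain}
\|h(t)-\mathsf u(t,t')h(t')\|_{H^{j+1}}\le C\la t-t'\ra^5\sup_{t'\le\tau\le t}\|h(\tau)\|_{H^j}.
\end{equation}
Applying this for $j=0,1,2,3$ gives (c). Since $\mathsf u$ is complex-linear, \eqref{gain} also shows that $\os$ maps $H^j$ to $H^{j+1}$ with norm at most $Ce^{C(t-t')}$. By \eqref{ccr} and (a), $\os^*$ obeys the same bound on $H^j$. This proves (b).
\end{proof}

The next estimate shows that the modes omitted from the noise are not amplified at first.

\begin{prop}\label{high}
Assume \eqref{A1}. Then the linearization around $\phi$ satisfies
\[
\big\|\big(\Theta(t,0)-e^{it\Delta}\big)(1-\Pi_J)\big\|\le Ce^{Ct}J^{-1/18},\qquad0\le t\le T_N .
\]
\end{prop}

\begin{proof}
From $\frac d{dt}\|x\phi\|\le2\|\nabla\phi\|$ we get $\|x\phi(t)\|\le C\la t\ra$. The inequality $\|\phi\|_{L^\infty}\le C\|\phi\|_{L^2}^{5/8}\|\phi\|_{H^4}^{3/8}$ on unit balls then gives $|\phi(t,x)|\le C\la t\ra\la x\ra^{-1/2}$. Since $V$ and $\mu$ have bounded support, $\|\ob f\|+\|\om\bar f\|\le C\la t\ra^2\|\la x\ra^{-1}f\|$. By Duhamel's formula it suffices to bound $\la x\ra^{-1}e^{i\tau\Delta}h$ in $L^2([0,t]\times\rr^3)$ for a unit vector $h$ with $\Pi_Jh=0$.

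Let $\chi=(1-M^{-2}\Delta)^{-1}$ with $M\ge1$. The local smoothing estimate
\[
\|\la x\ra^{-1}e^{i\tau\Delta}f\|_{L^2(\rr\times\rr^3)}\le C\|f\|_{H^{-1/2}}
\]
of \cite{KY} bounds the contribution of $(1-\chi)h$ by $CM^{-1/2}$. For $\chi h$ we use duality. If $F=\chi e^{-i\tau\Delta}\la x\ra^{-1}f$, then
\[
\|(1-\Pi_J)F\|\le CJ^{-1/6}\big(\|\nabla F\|+\|xF\|\big)\le C\la\tau\ra MJ^{-1/6}\|f\| .
\]
Choose $M=J^{1/9}$.
\end{proof}

\subsection{Stability of Pseudo-Orbits}
Divide an interval $[t_0,T]$ into $\lceil T-t_0\rceil$ equal parts. A \emph{$\rho$-pseudo-orbit} is obtained by solving \eqref{eff} on each part and adding, at the right endpoint of each part, a jump of $H^4$ norm at most $\rho$. For $t\le T$ define
\[
\|h\|_{(t)}=\|h\|_{H^4}+e^{\lambda(T-t)}\|h\| .
\]

\begin{prop}\label{stab}
Assume \eqref{A}, fix $\varrho>0$, and let $0\le t_0\le T\le T_N$. Let $u_1,u_2$ be pseudo-orbits. Let $\Sigma$ be the sum of the norms of all their jumps, where a jump at time $t$ is measured in $\|\cdot\|_{(t)}$. Suppose that $\|u_i(t_0)-\phi(t_0)\|_{(t_0)}+\Sigma\le N^{-\varrho}$ for $i=1,2$. Then both exist on $[t_0,T]$, both stay within $N^{-\varrho/2}$ of $\phi$ in $H^4$, and
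\[
\sup_{t_0\le t\le T}\|u_1(t)-u_2(t)\|_{(t)}\le N^{o(1)}\big(\|u_1(t_0)-u_2(t_0)\|_{(t_0)}+\Sigma\big).
\]
\end{prop}

\begin{proof}
By \eqref{A2} and Proposition \ref{smooth}(c), we have $\|\Theta(t,t')h\|_{(t)}\le N^{o(1)}\|h\|_{(t')}$ for $t'\le t\le T$. As long as $\|u_i-\phi\|_{H^4}\le N^{-\varrho/2}$, the difference $w=u_1-u_2$ solves the linearized equation between jumps, with a source bounded by $CN^{-\varrho/2}\|w\|_{H^j}$ in $H^j$ for $j=0$ and $j=4$. In Duhamel's formula the source contributes at most $N^{-\varrho/2+o(1)}\sup_t\|w\|_{(t)}$, which can be absorbed. This gives the stated bound. Applied to the pairs $(u_i,\phi)$, it gives $\|u_i-\phi\|_{H^4}\le N^{-\varrho+o(1)}$ and closes the bootstrap.
\end{proof}

\section{Estimates for the Pair Excitations}\label{sec:pair}
In this section $u$ solves \eqref{eff} on $[0,\tau]$, where $\tau\le1$, and
\[
\|u\|_{H^1}\le R,\qquad\|u\|_{H^4}\le K,\qquad K\ge1 .
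\]
Constants may depend on $R$ but not on $K$. The operators $\oc,\os,\cU_t$ refer to $\Theta_B(t,0)$. We subtract the short range correlations from the pair annihilation operator:
\[
k(x,y)=-w_N(x-y)u(x)u(y),\qquad A_{xy}=a_xa_y-k(x,y).
\]
The two results of this section are a space-time bound for $A_{xy}$ and an exponentially accurate expansion over one time step. Neither uses the sign of $v$ or a bound on the energy of the excitations.

\begin{prop}\label{kato}
There is an absolute constant $p\ge3$ such that $\|\oc\|+\|\os\|\le C$ and $\|\os\|_\HS\le CK^p$, and such that the function
\[
\Phi(t)=\Big(\iint|v_N(x-y)|\,\|A_{xy}\,\cU_t\xi\|^2dxdy\Big)^{1/2}
\]
satisfies $N^{-\beta/2}\|\Phi\|_{L^2(0,\tau)}+N^{-3\beta/2}\|\Phi\|_{L^\infty(0,\tau)}\le CK^p\|(\cN+1)\xi\|$.
\end{prop}

\begin{prop}\label{dyson}
Fix $\varepsilon\in(0,1]$ and $\delta>0$. Let $N$ be large, depending on $R,\varepsilon,\delta$, and let $\max(N^\delta,K^{2p})\le n\le N^{\sigma/10}$. For every $\xi\in\cF^{\le n}$ there are $\chi\in\rr$ and $\xi'\in\cF^{\le(1+\varepsilon)n}$ such that $\|\xi'-\xi\|\le N^{-\sigma/2}\|\xi\|$ and
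\[
\big\|e^{-i\tau\cH}W(\sqrt Nu(0))\xi-e^{i\chi}W(\sqrt Nu(\tau))\,\cU_\tau\xi'\big\|\le e^{-n}\|\xi\| .
\]
\end{prop}

\subsection{Proof of Proposition \ref{kato}}
In this proof $X\lesssim X'$ means $X\le CK^pX'$ for some absolute $p$. Since $\|\om\|\le C\|u\|_\infty^2$, the bound $\|\oc\|+\|\os\|\le C$ follows from \eqref{std} and Gr\"onwall's inequality.

Call a Hilbert space valued function $F$ on $[0,\tau]\times\rr^d$ \emph{controlled by $M$} if
\[
\|F(0)\|_{L^2}+\sup_t\|(i\partial_t+\Delta)F\|_{L^2}\lesssim M .
\]
For $d=3$ the endpoint Strichartz estimate \cite{KT} then gives $\|F\|_{L^2_tL^6_x}\lesssim M$. For $d=6$ we apply the same estimate in the variable $x-y$. Since $\|v_N\|_{3/2}\le CN^\beta$, we get
\begin{equation}\label{rel}
\int_0^\tau\!\!\iint|v_N(x-y)|\,\|F(t,x,y)\|^2\,dxdydt\lesssim N^\beta M^2 .
\end{equation}

\emph{Step 1: the kernel $k$.} By \eqref{scat} and Hardy's inequality, $\|k(x,\cdot)\|\lesssim|u(x)|$. Also by \eqref{scat}, the kernel $r=(i\partial_t+\Delta_x+\Delta_y)k-\om$ equals
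\begin{multline*}
-2\nabla w_N(x-y)\cdot\big(\nabla u(x)\,u(y)-u(x)\nabla u(y)\big)\\
-w_N(x-y)\,(i\partial_t+\Delta_x+\Delta_y)\big(u(x)u(y)\big).
\end{multline*}
The second term is $\lesssim1$ in $L^2(\rr^6)$ by Hardy's inequality. So is the first, because
\[
\|\nabla u(\cdot+z)\,u-u(\cdot+z)\nabla u\|\lesssim\min(|z|,1),\qquad\int_{\rr^3}\frac{\min(|z|^2,1)}{|z|^4}\,dz<\infty .
\]
Hence $\|k\|_\HS+\|r\|_\HS\lesssim1$.

\emph{Step 2: the kernel $\os$.} Take $\on=k$ in \eqref{nf} and consider the part that is antilinear in the initial datum. For $\os'=\os-k\bar\oc$ this gives
\[
i\partial_t\os'=\og\os'+(\ob k+k\bar\ob-r)\bar\oc+k\bar\om\os,\qquad\os'(0)=-k(0).
\]
The source is $\lesssim1$ in Hilbert--Schmidt norm and $\og$ is self-adjoint. Therefore $\|\os'\|_\HS+\|\os\|_\HS\lesssim1$, and $\os'$ is controlled by $1$ as a function of $x$ with values in $L^2_y$. Put $\rho_t(x)=\|\os(x,\cdot)\|^2$. Using also $\|(k\bar\oc)(x,\cdot)\|\lesssim|u(x)|$, we obtain
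\begin{equation}\label{rho}
\sup_t\|\rho_t\|_{L^1}+\int_0^\tau\|\rho_t\|_{L^3}\,dt\lesssim1 .
\end{equation}

\emph{Step 3: the pairing kernel.} We have $i\partial_t\oc=\og\oc+\om\bar\os$ and $i\partial_t\os=\og\os+\om\bar\oc$. By \eqref{ccr}, the kernel $\mathsf p=\oc\os^T$ satisfies
\[
i\partial_t\mathsf p=\og\mathsf p+\mathsf p\og^T+\om+\om\,\overline{\os\os^*}+\os\os^*\om .
\]
The term $\om$ cancels in the equation for $\mathsf p-k$. By Steps 1 and 2, $\mathsf p-k$ is controlled by $1$ on $\rr^6$.

\emph{Step 4: conclusion.} Let $b_x$ denote the right side of \eqref{bog}. The commutation relations give
\[
\cU_t^*A_{xy}\,\cU_t\xi=(\oc a)_x(\oc a)_y\xi+(\mathsf p-k)(x,y)\xi+(\os a^*)_xb_y\xi+(\os a^*)_y(\oc a)_x\xi .
\]
The first term is $(\oc\otimes\oc)F$, where $F(x,y)=a_xa_y\xi$ has norm at most $\|\cN\xi\|$ in $L^2(\rr^6;\cF)$. Since $(i\partial_t+\Delta)\oc=\ob\oc+\om\bar\os$ has operator norm $\lesssim1$, this term is controlled by $\|\cN\xi\|$. So \eqref{rel} handles the first two terms. For the third term we use
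\begin{gather*}
\|(\os a^*)_x\psi\|^2\le\rho_t(x)\|(\cN+1)^{1/2}\psi\|^2,\qquad\big\||v_N|*\rho_t\big\|_\infty\le CN^\beta\|\rho_t\|_{L^3},\\
\int\|(\cN+1)^{1/2}b_y\xi\|^2dy\lesssim\|(\cN+1)\xi\|^2,
\end{gather*}
together with \eqref{rho}. The fourth term is treated in the same way. This proves the $L^2$ bound. At each time, all four terms are $\lesssim\|(\cN+1)\xi\|$ in $L^2(\rr^6;\cF)$. Since $|v_N|\le CN^{3\beta}$, the $L^\infty$ bound follows.\qed

\subsection{Proof of Proposition \ref{dyson}}
Put $W_t=W(\sqrt Nu(t))$ and $B_{xy}=u(x)a_y+u(y)a_x$. Since $Nf_N=N-w_N$,
\[
W_t^*a_xa_yW_t=Nf_N(x-y)u(x)u(y)+\sqrt NB_{xy}+A_{xy}.
\]
We insert this identity and its adjoint into $\cH$ and use \eqref{eff}. The generator $W_t^*\cH W_t+(i\partial_tW_t^*)W_t$ is then the sum of a real number, of $\mathbb H(t)$, and of
\begin{multline*}
\mathcal R=\sqrt N\big(a(e)+a^*(e)\big)+\frac1{2\sqrt N}\iint v_N(x-y)\big(A_{xy}^*B_{xy}+B_{xy}^*A_{xy}\big)dxdy\\
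+\frac1{2N}\iint v_N(x-y)A_{xy}^*A_{xy}\,dxdy .
\end{multline*}
Here $e=((v_Nf_N-\mu)*|u|^2)u$, and $\|e\|\le CK^3N^{-1/2-\sigma}$ by \eqref{sigma}. For a suitable real $\chi(t)$, the unitary family $e^{-i\chi(t)}\cU_t^*W_t^*e^{-it\cH}W_0$ is thus generated by $\mathcal R_I(t)=\cU_t^*\mathcal R\,\cU_t$. By \eqref{bog}, $\mathcal R_I$ changes the particle number by at most four.

Define an operator from $\cF$ to $\cF^2\oplus L^2(\rr^6;\cF)^2$ by
\[
\mathcal X\psi=\Big(N^{-\frac\sigma2}\psi,\ N^{\frac{1+\sigma}2}a(e)\psi,\ N^{-\frac{1+\beta}4}|v_N|^{\frac12}A_{xy}\psi,\ N^{-\frac{1-\beta}4}|v_N|^{\frac12}B_{xy}\psi\Big),
\]
where $v_N$ is evaluated at $x-y$. Then $\mathcal R=\mathcal X^*\mathcal D\mathcal X$ for a matrix $\mathcal D$ of multiplication operators with $\|\mathcal D\|\le1$. Let $\mathcal Y(t)=\mathcal X\,\cU_t\one(\cN\le2n)$. We interpolate the two bounds of Proposition \ref{kato}, and we use $\|\cN^{1/2}\cU_t\psi\|\le CK^p\|(\cN+1)^{1/2}\psi\|$ for the other components. Since $\sigma\le\frac{1-\beta}4$, there is $q>2$ such that, after enlarging $p$,
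\[
\|\mathcal Y(\cdot)\psi\|_{L^q(0,\tau)}\le\epsilon_N\|\psi\|,\qquad\epsilon_N=CK^pnN^{-\sigma/2}\le CN^{-7\sigma/20},
\]
and $\sup_t\|\mathcal Y(t)\|\le N$. By duality, $\|\int_0^t\mathcal Y^*F\,dt'\|\le\epsilon_N\|F\|_{L^{q'}}$. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from $L^{q'}$ to $L^q$, with $q'<q$, remains bounded when its kernel is restricted to $t'<t$, with a loss depending only on $q$. Hence
\[
\Big\|\mathcal Y(t)\int_0^t\mathcal Y(t')^*F(t')\,dt'\Big\|_{L^q(0,\tau)}\le C\epsilon_N^2\|F\|_{L^{q'}}\le C\epsilon_N^2\|F\|_{L^q}.
\]

Let $\xi_0=\xi$ and $\xi_{l+1}(t)=-i\int_0^t\mathcal R_I\xi_l\,dt'$, and put $j=\lfloor\varepsilon n/4\rfloor$. Then $\xi_l\in\cF^{\le n+4l}$, so that $\mathcal R_I\xi_l=\mathcal Y^*\mathcal D\mathcal Y\xi_l$ for $l<j$. By induction,
\[
\|\mathcal Y\xi_l\|_{L^q}\le\epsilon_N(C\epsilon_N^2)^l\|\xi\|,\qquad\sup_t\|\xi_l(t)\|\le(C\epsilon_N^2)^l\|\xi\|\qquad(l<j),
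\]
where $C\epsilon_N^2\le\frac12N^{-\sigma/2}$. The sum $\sum_{l<j}\xi_l$ solves $i\partial_t\psi=\mathcal R_I\psi$ up to the source $-\mathcal R_I\xi_{j-1}$. The norm of this source is at most $N^{2-\sigma(j-1)/2}\|\xi\|\le e^{-n}\|\xi\|$. Since the exact propagator is unitary, $\xi'=\sum_{l<j}\xi_l(\tau)$ has the required properties.\qed

\section{Proof of Theorem \ref{main}}
\subsection{Fock Space Estimates}
Our exponential tail bounds come from one observation.

\begin{lemma}\label{band}
Let $\mathcal M$ be a self-adjoint operator with spectrum in $\{0,1,2,\dots\}$, and let $\mathcal K_n$ be the range of $\one(\mathcal M\le n)$. Let $X$ be self-adjoint and map each $\mathcal K_n$ into $\mathcal K_{n+b}$. If $|\la\psi,X\psi\ra|\le\Lambda\|\psi\|^2$ on $\mathcal K_{n+jb}$, then
\[
\|\one(|X|>\vartheta\Lambda)\xi\|\le\vartheta^{-j}\|\xi\|\qquad\text{for }\xi\in\mathcal K_n,\ \vartheta>1 .
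\]
\end{lemma}

\begin{proof}
The vector $X^j\xi$ is unchanged if $X$ is compressed to $\mathcal K_{n+jb}$. Hence $\|X^j\xi\|\le\Lambda^j\|\xi\|$, and Chebyshev's inequality applies.
\end{proof}

We will use this with $\mathcal M=\cN$, and with $X=\cU_t^*\cN_E\,\cU_t$, $b=2$ or $X=W(f)^*\cN_EW(f)$, $b=1$. The required form bounds follow from \eqref{ccr}, \eqref{bog} and the commutation relations. For unit vectors $\psi\in\cF^{\le n}$,
\begin{subequations}
\begin{align}
\|\cN_E^{1/2}\cU_t\psi\|&\le(1+2\|P_E\os\|)\sqrt n+\|P_E\os\|_\HS,\label{fb1}\\
\|\cN_E^{1/2}W(f)\psi\|&\le\sqrt n+\|P_Ef\| .\label{fb2}
\end{align}
\end{subequations}
The following consequence does not track the growth rate. It will be used at the beginning and at the end of the evolution.

\begin{cor}\label{crude}
Let $u$ solve \eqref{eff} on $[0,t]$ with $\|u(0)\|_{H^4}\le R$ and $\|u\|_{H^1}\le R$. There is $C_1=C_1(R)\ge1$ such that the following holds for each $\delta>0$ and large $N$. Suppose that $n\ge N^\delta$ and $n':=e^{C_1(t+1)}n\le N^{\sigma/10}$. For every unit vector $\xi\in\cF^{\le n}$ there are $\chi\in\rr$ and $\xi_t\in\cF^{\le n'}$ with $\|\xi_t-\cU_t\xi\|\le N^{-\sigma/3}$ and
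\[
e^{-it\cH}W(\sqrt Nu(0))\xi=e^{i\chi}W(\sqrt Nu(t))\xi_t+O(e^{-cN^\delta}).
\]
Moreover, $\one(\cN>n')\,\cU_t\xi=O(e^{-cN^\delta})$.
\end{cor}

\begin{proof}
By \eqref{std} we can take $K=e^{C(t+1)}$. Replace $n$ by $K^{2p}n$. On an interval of length at most one, Proposition \ref{kato}, Lemma \ref{band} and \eqref{fb1} show that the Bogoliubov propagator maps $\cF^{\le2n}$ into $\cF^{\le Cn}$, up to an operator of norm $e^{-cn}$. Combine this with Proposition \ref{dyson} for $\varepsilon=1$, and iterate $\lceil t\rceil=O(\log N)$ times.
\end{proof}

We measure an operator $X$ on the states near a condensate $\varphi$ by
\[
\|X\|_{\varphi,n}=\big\|XW(\sqrt N\varphi)\one(\cN\le n)\big\| .
\]
For an operator $0\le O\le1$ on $L^2(\rr^{3\ell})$, let $O_N$ be the average of $O_{i_1\dots i_\ell}$ over all $\ell$-tuples of distinct particles. Then $\la\Psi_N,O_N\Psi_N\ra=\Tr O\gamma_N^{(\ell)}$. We write $O[\psi]=\Tr\big(O[\psi]^{(\ell)}\big)$.

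\begin{lemma}\label{conc}
If $r\ge N^{-1/4}$ and $\dist(\varphi,\cc\psi)\le r$ in $L^2$, then
\[
\big\|\one\big(|O_N-O[\psi]|>12\sqrt\ell\,r\big)\cP_N\big\|_{\varphi,N^{1/4}}\le e^{-cN^{1/4}}.
\]
\end{lemma}

\begin{proof}
Let $E=\{\psi\}^\perp$ and $j=\lfloor N^{1/4}\rfloor$. By \eqref{fb2} and Lemma \ref{band}, we may insert $\one(\cN_E\le8r^2N)$ to the left of the Weyl operator, with an error $2^{-j}$. This projection commutes with $\cP_N$. If $\Psi$ is a unit vector in the $N$th sector with $\cN_E\le9r^2N$, then $\|(1-[\psi]^{(\ell)}\otimes1)\Psi\|\le3\sqrt\ell\,r$. Hence $|\la\Psi,(O_N-O[\psi])\Psi\ra|\le6\sqrt\ell\,r$. Now apply Lemma \ref{band} with $\mathcal M=\cN_E$, $b=\ell$ and $\vartheta=2$.
\end{proof}

\subsection{Re-centering the Condensate}
Let $E\subset L^2$ be a complex subspace of finite dimension $d$. For Borel sets $S\subset E$ put
\begin{equation}\label{povm}
\cT_E(S)=\pi^{-d}\int_SW(z)\,\one(\cN_E=0)\,W(z)^*dz .
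\end{equation}
These operators act on the first factor of $\cF=\cF(E)\otimes\cF(E^\perp)$. Completeness of coherent states gives $0\le\cT_E(S)\le\cT_E(E)=1$, so that $\|\cT_E(S)\psi\|^2\le\la\psi,\cT_E(S)\psi\ra$. We recall two more standard facts. First, anti-Wick ordering gives
\begin{equation}\label{aw}
\int e^{2i\re\la f,z\ra}\cT_E(dz)=e^{-\|f\|^2/2}e^{i(a(f)+a^*(f))},\qquad f\in E .
\end{equation}
Second, on an eigenspace of $\cN_E$ the variable $\|z\|^2$ has the Gamma law with parameter $\cN_E+d$. Consequently
\begin{equation}\label{gamma}
\cT_E(\|z\|^2>r)\le2^{\cN_E+d}e^{-r/2},\qquad\cT_E(\|z\|^2\le r)\le2^{-\cN_E}e^r .
\end{equation}

The next proposition says that the many-body state is carried by pseudo-orbits.

\begin{prop}\label{shadow}
Fix $R>0$ and $\delta\in(0,\frac\sigma{20}]$, and let $0\le t\le T_N$. Suppose that all $N^{-1/2+2\delta}$-pseudo-orbits starting at $\varphi$ exist on $[0,t]$ and are bounded by $R$ in $H^4$. Then for every operator $X$ with $\|X\|\le1$,
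\[
\|Xe^{-it\cH}\|_{\varphi,N^\delta}\le e^{C\log^2N}\Big(\sup_{\varphi'}\|X\|_{\varphi',N^{2\delta}}+e^{-cN^\delta}\Big),
\]
where $\varphi'$ runs over the endpoints of these pseudo-orbits.
\end{prop}

\begin{proof}
Fix $\varepsilon\in(0,\frac1{20}]$, independent of $N$, with $(1+20\varepsilon)^{T_N+1}\le N^\delta$. Let $u$ be a solution bounded by $R$ in $H^4$ on $[0,\tau]$, where $\tau\le1$, and let $N^\delta\le n\le N^{2\delta}$. We claim that
\begin{equation}\label{step}
\|Xe^{-i\tau\cH}\|_{u(0),n}\le N^C\sup_{\|z\|_{H^4}\le C\sqrt n}\|X\|_{u(\tau)+z/\sqrt N,\,(1+20\varepsilon)n}+e^{-cn}.
\end{equation}
Since $C\sqrt{n/N}\le N^{-1/2+2\delta}$, the proposition follows by iterating \eqref{step} $\lceil t\rceil$ times.

Let $\xi\in\cF^{\le n}$ be a unit vector, take $\xi'$ from Proposition \ref{dyson}, and put $\psi=\cU_\tau\xi'$. Let $E$ be the spectral subspace of $\os\os^*$ for the eigenvalues larger than $\varepsilon^2$. Then $\dim E\le\varepsilon^{-2}\|\os\|_\HS^2\le C$ and $\|P_{E^\perp}\os\|\le\varepsilon$. By Proposition \ref{smooth}(b), $(\os\os^*)^4$ maps $L^2$ to $H^4$. Hence $\|z\|_{H^4}\le C\|z\|$ on $E$.

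Apply Lemma \ref{band} and \eqref{fb1} to $E^\perp$ and to $E$, with $j=\lfloor\varepsilon n\rfloor$ and $\vartheta=1+\varepsilon$. For large $n$,
\[
(1+\varepsilon)\big((1+2\varepsilon)\sqrt{(1+3\varepsilon)n}+C\big)^2\le(1+20\varepsilon)n .
\]
So, with an error $e^{-cn}$, we may replace $\psi$ by
\[
\tilde\psi=\one\big(\cN_{E^\perp}\le(1+20\varepsilon)n\big)\one(\cN_E\le Cn)\psi .
\]
By \eqref{povm} and \eqref{gamma}, for a large constant $C'$,
\[
\tilde\psi=\int_{z\in E,\ \|z\|^2\le C'n}W(z)\xi_z\,dz+O(e^{-n}),\qquad\xi_z=\pi^{-\dim E}\one(\cN_E=0)W(z)^*\tilde\psi .
\]
If $E=\{0\}$, the integral is a single term. Since $W(z)$ commutes with $\cN_{E^\perp}$, we have $\xi_z\in\cF^{\le(1+20\varepsilon)n}$ and $\|\xi_z\|\le2$. The domain of integration has volume at most $N^C$. Finally, $W(\sqrt Nu(\tau))W(z)$ equals $W(\sqrt Nu(\tau)+z)$ up to a phase. This proves \eqref{step}.
\end{proof}

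\subsection{The State at an Intermediate Time}
From now on we assume \eqref{A}. Put
\[
t_0=\theta\lambda^{-1}\log N,\qquad\phi_*=\phi(t_0),
\]
and write $\Theta,\Theta_B,\os,\cU$ for the objects attached to $\phi$ on $[0,t_0]$. Factors $e^{C(t_0+1)}$ are bounded by $N^{C\theta}$, where $C$ is independent of $\theta$. We fix $\theta>0$ so small that each of the finitely many powers $N^{C\theta}$ below, including $N^{2\theta}$, is at most $N^{\sigma/100}$.

Set $\alpha_0=\theta/4$ and let $\alpha\le\alpha_0$. For small $c>0$, Proposition \ref{high} gives $\|\Theta(t_1,0)(1-\Pi)\|\le2$ at the time $t_1=c\alpha\log N\le t_0$. By \eqref{A2}, there is then $\nu\in(0,\alpha/10]$ with
\begin{equation}\label{nu}
\|\Theta\|\le N^{\theta+o(1)},\qquad\|\Theta(1-\Pi)\|\le N^{\theta-4\nu}.
\end{equation}

Let $\xi_*=\cU\Omega$ and $\cW=d_N\cP_NW(\sqrt N\phi_*)$. Corollary \ref{crude} with $n=N^\theta$ shows that $\xi_*\in\cF^{\le n_*}$ up to $O(N^{-\infty})$, where $n_*=N^{C\theta}$. Together with \eqref{proj} and the first bound of Lemma \ref{llt}, it also gives
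\begin{equation}\label{init}
\|\Psi_N(t_0)-e^{i\chi}\cW\xi_*\|\le Cn_*^{1/4}N^{-\sigma/3}\le N^{-\sigma/4}.
\end{equation}

\begin{lemma}\label{modes}
There is a subspace $E\perp\phi_*$ with $\dim E\le C\log^2N$ such that, for $\tilde E=\cc\phi_*\oplus E$,
\[
\|z\|_{H^4}\le N^{C\theta}\|z\|\ \text{ on }\tilde E,\qquad\|P_{\tilde E^\perp}\Theta_B\|\le3,\qquad\one(\cN_{\tilde E^\perp}>N^\nu)\xi_*=O(N^{-\infty}).
\]
\end{lemma}

\begin{proof}
Let $\sinh r_1\ge\sinh r_2\ge\dots$ be the singular values of $\os$. By the polar decomposition of a symplectic map, the singular values of the real-linear operator $\Theta_B$ are $e^{\pm r_j}$. Hence $\|\wedge^d\Theta_B\|=e^{r_1+\dots+r_d}$ for every $d$. Write $\Theta_B$ as a product of $\lceil t_0\rceil$ propagators over intervals of length at most one, with corresponding sequences $r^{(i)}$. Norms of exterior powers are submultiplicative, so $(r_j)$ is weakly majorized by $\sum_ir^{(i)}$. Proposition \ref{kato} then gives
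\[
\|r\|_{\ell^2}\le\sum_i\|r^{(i)}\|_{\ell^2}\le C\log N,\qquad\sum_j\min(1,\sinh^2r_j)\le C\log^2N .
\]

Let $P_\perp=1-|\phi_*\ra\la\phi_*|$, and let $E$ be the spectral subspace of $P_\perp\os\os^*P_\perp$ for the eigenvalues larger than $1$. By the min-max principle,
\[
\dim E+\|P_{\tilde E^\perp}\os\|_\HS^2\le C\log^2N,\qquad\|P_{\tilde E^\perp}\os\|\le1 .
\]
The bound on $P_{\tilde E^\perp}\Theta_B$ follows from \eqref{ccr}. The last claim follows from Lemma \ref{band} and \eqref{fb1}, with $n=0$ and $j=\lfloor cN^\nu\rfloor$. The $H^4$ bound holds because $(P_\perp\os\os^*P_\perp)^4$ maps $L^2$ to $H^4$ with norm at most $N^{C\theta}$.
\end{proof}

Define $\Theta_B\zeta$ by $\re\la f,\Theta_B\zeta\ra=\re\la\Theta_B^\dagger f,\zeta\ra$, and similarly for other bounded operators. By \eqref{bog},
\begin{equation}\label{wig}
\big\la\xi_*,e^{i(a(f)+a^*(f))}\xi_*\big\ra=e^{-\|\Theta_B^\dagger f\|^2/2}=\EE\,e^{2i\re\la f,\Theta_B\zeta\ra}.
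\end{equation}
Let $\zeta'$ be an independent copy of $\zeta$, and set
\[
z_B=P_E(\Theta_B\zeta+\zeta'),\qquad y_0=\re\la\phi_0,\zeta\ra,\qquad F_L(y)=Le^{-2L^2y^2},\qquad L=N^{\sigma/10}.
\]
The variable $y_0$ has variance $\frac14$ and is independent of $\zeta^\perp$. Moreover, $\EE F_L(y_0)=L(1+L^2)^{-1/2}\le1$.

\begin{lemma}\label{weight}
For every Borel set $S\subset E$,
\[
\|\cW\cT_E(S)\xi_*\|^2\le\EE\big(F_L(y_0)\one_S(z_B)\big)+CN^{-\sigma/10}.
\]
\end{lemma}

\begin{proof}
By the first bound in \eqref{gamma}, removing from $S$ the points with $\|z\|^2>Cn_*$ changes $\cT_E(S)\xi_*$ by $O(N^{-\infty})$. The second bound then shows that $\cT_E(S)\xi_*\in\cF^{\le C'n_*}$ up to $O(N^{-\infty})$. Apply Lemma \ref{llt} with $u=\phi_*$. Since $E\perp\phi_*$, the operator $\hat y=\frac12(a(\phi_*)+a^*(\phi_*))$ commutes with $\cT_E(S)$. Using $\cT_E(S)^2\le\cT_E(S)$, we get
\[
\|\cW\cT_E(S)\xi_*\|^2\le\la\xi_*,F_L(\hat y)\cT_E(S)\xi_*\ra+CN^{-\sigma/10}.
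\]
By \eqref{aw} and \eqref{wig}, the inner product equals $\EE(F_L(y_B)\one_S(z_B))$, where $y_B=\re\la\phi_*,\Theta_B\zeta\ra$. By \eqref{gauge} and Proposition \ref{smooth}(a), $\EE|y_B-y_0|\le N^{-\sigma+C\theta}$. Since $|F_L'|\le2L^2$, we may replace $y_B$ by $y_0$.
\end{proof}

\subsection{Comparison with the Random Solutions}
Put $\eta_*=\Theta\eta$.

\begin{lemma}\label{couple}
There is an event $\Gamma$, determined by $\eta$, with $\PP(\Gamma^c)=O(N^{-\infty})$, on which
\begin{gather}
\|\eta\|_{H^4}\le N^{2\alpha},\qquad\|\eta_*\|\le N^{\theta+o(1)},\qquad\dist\big(\eta_*-P_E\eta_*,\,i\rr\phi_*\big)\le CN^{2\alpha},\label{c1}\\
\sup_{t\le t_0}\|\phi^\omega(t)-\phi(t)\|_{H^4}\le N^{-\frac12+C\theta},\quad\big\|\phi^\omega(t_0)-\phi_*-N^{-\frac12}\eta_*\big\|_{H^4}\le N^{-1+C\theta}.\label{c2}
\end{gather}
Moreover, outside an event of probability $O(N^{-\infty})$,
\begin{equation}\label{c3}
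\|z_B-P_E\eta_*\|\le N^{\theta-3\nu}+N^{2\theta}|y_0| .
\end{equation}
\end{lemma}

\begin{proof}
A centered Gaussian vector $X$ in a Hilbert space satisfies $\|X\|^2\le\log^2N\cdot\EE\|X\|^2$ outside an event of probability $O(N^{-\infty})$. Since $\|e_j\|_{H^4}^2\le Cj^{4/3}$, we have $\EE\|\eta\|_{H^4}^2\le CN^{7\alpha/3}$. Also $\EE\|P_{\tilde E}\eta_*\|^2\le C\|\Theta\|^2\dim\tilde E$. Let $\Gamma$ be the event on which the two corresponding bounds hold. On $\Gamma$, Lemma \ref{modes}, Proposition \ref{smooth}(a) and \eqref{gauge} give
\[
\|P_{\tilde E^\perp}\eta_*\|\le3\|\eta\|+\|(\Theta-\Theta_B)\eta\|\le4N^{2\alpha},\qquad|\re\la\phi_*,\eta_*\ra|=|\re\la\phi_0,\eta\ra|\le N^{2\alpha}.
\]
This proves \eqref{c1}. Gr\"onwall's inequality in $H^4$ on $[0,t_0]$ gives \eqref{c2}.

By \eqref{gauge} we have $P_E\Theta(i\phi_0)=0$. Therefore
\[
z_B-P_E\eta_*=P_E(\Theta_B-\Theta)\zeta+P_E\zeta'+P_E\Theta(1-\Pi)\zeta^\perp+y_0P_E\Theta\phi_0 .
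\]
Proposition \ref{smooth}(a) and Lemma \ref{modes} give $\|P_E(\Theta_B-\Theta)\|\le N^{-\sigma+C\theta}$. By \eqref{nu}, each of the first three terms has mean square at most $CN^{2(\theta-4\nu)}\log^2N$. This yields \eqref{c3}.
\end{proof}

\subsection{Conclusion of the Proof}
Let $R'=\max(R,R_0)+1$, and let $C_2$ dominate the constants that \eqref{std} and Corollary \ref{crude} attach to $R'$. Choose $\kappa>0$ with
\[
\kappa\le\nu,\qquad\lambda\kappa\le\nu,\qquad4C_2\kappa\le\nu .
\]
For $t\le t_0$, Corollary \ref{crude} and Lemma \ref{conc} show that $\gamma_N^{(\ell)}(t)$ is within $CN^{-1/4}$ of $[\phi(t)]^{(\ell)}$ in trace norm. Then \eqref{twa} follows from \eqref{c2}.

Now let $t_0\le t\le T_N+\kappa\log N$. Fix $0\le O\le1$ and $x\in[0,1]$. Define an event, an open subset of $E$ and a projection by
\begin{gather*}
\Gamma_x=\Gamma\cap G_t\cap\big\{O[\phi^\omega(t)]\le x\big\},\\
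S=\bigcup_{\omega\in\Gamma_x}\big\{z\in E:\|z-P_E\eta_*(\omega)\|<2N^{\theta-3\nu}\big\},\\
X=\one\big(O_N>x+12\sqrt\ell\,N^{-2\nu}\big)\cP_N .
\end{gather*}
We split $\xi_*=\cT_E(S)\xi_*+\cT_E(E\setminus S)\xi_*$. All estimates below are uniform in $t$, $O$ and $x$.

\emph{Step 1: the weight of $E\setminus S$.} If $|y_0|>L^{-1/2}$, then $F_L(y_0)=O(N^{-\infty})$. If $|y_0|\le L^{-1/2}$ and \eqref{c3} holds, then $\omega\in\Gamma_x$ implies $z_B\in S$. Since $\Gamma_x$ is independent of $y_0$, Lemma \ref{weight} gives
\begin{equation}\label{s1}
\|\cW\cT_E(E\setminus S)\xi_*\|^2\le\PP(\Gamma_x^c)+CN^{-\sigma/10}.
\end{equation}

\emph{Step 2: expansion of the other part.} We have $\cT_E(S)=\cT_{\tilde E}(\cc\phi_*+S)$. By \eqref{aw} and \eqref{wig}, the measure $\la\xi_*,\cT_{\tilde E}(\cdot)\xi_*\ra$ is the law of $P_{\tilde E}(\Theta_B\zeta+\zeta')$. Consider the coefficient of $\phi_*$ in this vector. By \eqref{gauge}, \eqref{nu} and Proposition \ref{smooth}(a), its real part has variance at most $1$ and its imaginary part has variance at most $N^{2\theta+o(1)}$. With an error $O(N^{-\infty})$ we may therefore replace $\cc\phi_*+S$ by
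\[
\tilde S=\big\{z_0\phi_*+z':\ |\re z_0|\le N^\nu,\ |\im z_0|\le N^{2\theta},\ z'\in S\big\}.
\]
By Lemma \ref{modes} we may also replace $\xi_*$ by $\one(\cN_{\tilde E^\perp}\le N^\nu)\xi_*$. The set $\tilde S$ has volume at most $e^{C\log^3N}$. Hence \eqref{povm} gives
\begin{multline}\label{s2}
\|Xe^{-i(t-t_0)\cH}\cW\cT_E(S)\xi_*\|\\
\le e^{C\log^3N}\sup_{z\in\tilde S}\|Xe^{-i(t-t_0)\cH}\|_{\phi_*+z/\sqrt N,\,N^\nu}+O(N^{-\infty}).
\end{multline}

\emph{Step 3: each term follows a sample.} Let $z=z_0\phi_*+z'\in\tilde S$ and $\varphi=\phi_*+z/\sqrt N$. Choose $\omega\in\Gamma_x$ with $\|z'-P_E\eta_*\|<2N^{\theta-3\nu}$. By \eqref{c1}, there is a real $b$ with $|b|\le2N^{2\theta}$ and $\|z-\eta_*-ib\phi_*\|\le CN^{\theta-3\nu}$. By \eqref{c2} and Lemma \ref{modes}, the function $\tilde\varphi=e^{-ib/\sqrt N}\varphi$ satisfies
\[
\|\tilde\varphi-\phi^\omega(t_0)\|\le CN^{-\frac12+\theta-3\nu},\qquad\|\tilde\varphi-\phi^\omega(t_0)\|_{H^4}\le N^{-1/4}.
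\]

Put $T=\min(t,T_N-\kappa\log N)$, so that $e^{\lambda(T-t_0)}\le N^{1/2-\theta-\lambda\kappa}$. Let $u_1$ be any $N^{-1/2+2\nu}$-pseudo-orbit on $[t_0,T]$ starting at $\tilde\varphi$, and let $u_2=\phi^\omega$. In the notation of Proposition \ref{stab},
\[
\|u_2(t_0)-\phi_*\|_{(t_0)}\le N^{-\lambda\kappa+o(1)},\quad\|u_1(t_0)-u_2(t_0)\|_{(t_0)}\le CN^{-3\nu},\quad\Sigma\le CN^{2\nu-\theta}\log N .
\]
Since $\theta\ge40\nu$, that proposition applies with $\varrho=\lambda\kappa/2$. It shows that $u_1$ is bounded by $R_0+1$ in $H^4$, and that $\|u_1(T)-\phi^\omega(T)\|_{H^4}\le N^{-3\nu+o(1)}$.

Continue $u_1$ on $[T,t]$ as an exact solution. This interval has length at most $2\kappa\log N$, and $\omega\in G_t$. By \eqref{std} and a continuity argument, $u_1$ exists on $[T,t]$ and stays within $N^{-2\nu}$ of $\phi^\omega$ in $H^1$.

The pseudo-orbits starting at $\varphi$ are exactly the functions $u=e^{ib/\sqrt N}u_1$. For each of them $\dist(u(t),\cc\phi^\omega(t))\le N^{-2\nu}$, while $O[\phi^\omega(t)]\le x$. Lemma \ref{conc} gives $\|X\|_{u(t),N^{1/4}}\le e^{-cN^{1/4}}$. Corollary \ref{crude} on $[T,t]$ then gives
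\[
\|Xe^{-i(t-T)\cH}\|_{u(T),N^{2\nu}}\le e^{-cN^\nu},
\]
and Proposition \ref{shadow} with $\delta=\nu$ gives $\|Xe^{-i(t-t_0)\cH}\|_{\varphi,N^\nu}\le e^{-cN^\nu}$. Therefore \eqref{s2} is $O(N^{-\infty})$.

\emph{Step 4: trace norm.} Combining this with \eqref{init} and \eqref{s1}, we obtain
\begin{multline*}
\big\|\one\big(O_N>x+12\sqrt\ell\,N^{-2\nu}\big)\Psi_N(t)\big\|^2\\
\le\PP\big(G_t\cap\{O[\phi^\omega(t)]>x\}\big)+\PP(G_t^c)+CN^{-\sigma/10}.
\end{multline*}
Let $D_N=\gamma_N^{(\ell)}(t)-\EE(\one_{G_t}[\phi^\omega(t)]^{(\ell)})$. Integration over $x\in[0,1]$ yields $\Tr(OD_N)\le\PP(G_t^c)+CN^{-2\nu}$. Take $O=\one(D_N>0)$. Since $\Tr D_N=\PP(G_t^c)$,
\[
\Tr|D_N|=2\Tr(OD_N)-\Tr D_N\le\PP(G_t^c)+CN^{-2\nu},
\]
which proves \eqref{twa}.

If $\beta=0$ or $\mu\ge0$, conservation of mass and energy bounds the $H^1$ norm for all times. Then all samples are global, and $\Gamma\subset G_t$ for a suitable $R$. This gives the last statement of the theorem.\qed

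\section{Application: Unstable Standing Waves and the Soliton in $\rr^3$}\label{sec:app}
\subsection{The Linearization at a Standing Wave}
By Proposition \ref{high}, $e^{t\cL}$ differs from a unitary operator by a compact one. Its essential growth bound is therefore zero. By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, the spectrum of $\cL$ in any half-plane $\re z\ge\varepsilon>0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the first bound below holds for $j=0$ and some $\lambda'<\lambda$:
\begin{equation}\label{semi}
\|e^{t\cL}(1-P_+)\|_{H^j\to H^j}\le Ce^{\lambda't},\qquad c\la t\ra^me^{\lambda t}\le\|e^{t\cL}P_+\|\le C\la t\ra^me^{\lambda t}\qquad(t\ge0).
\end{equation}
The second bound is linear algebra. In particular, \eqref{A} holds. The range of $P_+$ lies in $H^4$ by elliptic regularity. By Proposition \ref{smooth}(c), the first bound in \eqref{semi} also holds for $j=4$ after increasing $\lambda'$. We may assume $\frac34\lambda<\lambda'<\lambda$.

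By \eqref{gauge}, $P_+(i\phi_0)=0$ and $\re\la\phi_0,e^{t\cL}h\ra$ is constant in $t$. For $h$ in the range of $P_+$ this constant vanishes, as one sees by letting $t\to-\infty$. For such $h$ we thus have
\begin{equation}\label{onto}
h=P_+\big(h-\la\phi_0,h\ra\phi_0\big),\qquad\dist(h,\cc\phi_0)\ge c\|h\| .
\end{equation}
It follows that $P_+\zeta^\perp$ is a nondegenerate Gaussian vector in the range of $P_+$. As $N\to\infty$, $P_+\eta$ converges to it in mean square and almost surely, by the convergence of series of independent Gaussians.

Writing a solution of \eqref{eff} as $e^{-i\varpi t}(\phi_0+h)$ gives $\partial_th=\cL h+\mathcal Q(h)$. Here $\mathcal Q(0)=0$ and, on the unit ball of $H^4$,
\[
\|\mathcal Q(h_1)-\mathcal Q(h_2)\|_{H^4}\le C(\|h_1\|_{H^4}+\|h_2\|_{H^4})\|h_1-h_2\|_{H^4}.
\]
If $P_+$ has rank one, then $\|e^{t\cL}\|_{H^4\to H^4}\le Ce^{\lambda t}$. In that case \eqref{Ua} is equivalent to the equation
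\[
h_a(t)=ae^{\lambda t}Y+\int_{-\infty}^te^{(t-t')\cL}\mathcal Q(h_a(t'))\,dt'
\]
in the class $\|h_a(t)\|_{H^4}=O(e^{\lambda t})$. For very negative times this has a unique solution, by the contraction principle. This justifies the definition of $U_a$.

\subsection{Proof of Theorem \ref{life}}
Choose $\alpha\le\alpha_0$ with $4\alpha<1-\lambda'/\lambda$. Then $\iota_N:=N^{2\alpha-1/2}e^{\lambda't_N}\to0$. Let $h(t)=e^{i\varpi t}\phi^\omega(t)-\phi_0$ and
\[
b(t)=\|P_+\eta\|\,e^{\lambda(t-t_N)}+\iota_Ne^{\lambda'(t-t_N)}.
\]
We work on the event $\Gamma$, where $\|\eta\|_{H^4}\le N^{2\alpha}$, and on the interval $0\le t\le t_N+s$. Constants may depend on $\max(s,0)$. By \eqref{semi}, the linear evolution of $h(0)$ is $O(b(t))$ in $H^4$. Moreover $\|e^{t\cL}\|_{H^4\to H^4}\le Ce^{5\lambda t/4}$, and $\int_0^te^{5\lambda(t-t')/4}b(t')^2dt'\le Cb(t)^2$. Duhamel's formula and a continuity argument show that, as long as $b(t)\le c$,
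\begin{equation}\label{boot}
\|h(t)\|_{H^4}\le Cb(t),\qquad\big\|h(t)-N^{-1/2}e^{t\cL}P_+\eta\big\|_{H^4}\le Cb(t)^2+C\iota_N .
\end{equation}

For (a), take $R=\|\phi_0\|_{H^1}+1$ in Theorem \ref{main} and let $s$ be very negative. If $\|P_+\eta\|\le e^{-\lambda s/2}$, then $\|h(t)\|_{H^4}\le C(e^{\lambda s/2}+\iota_N)$ for all $t\le t_N+s$. The probability of this condition tends to one as $s\to-\infty$, uniformly in $N$. This proves (a).

For (b), keep the same $R$ and put $M_N=N^{-1/2}e^{(t_N+s)\cL}$ on the range of $P_+$. By \eqref{semi} and the definition of $t_N$, we have $c\le\|M_N\|\le C$. For small fixed $\varepsilon>0$ consider the events
\[
\Gamma_1=\Gamma\cap\big\{\|P_+\eta\|\le\varepsilon,\ \|M_NP_+\eta\|\ge\tfrac\varepsilon4\|M_N\|\big\},\qquad\Gamma_2=\Gamma\cap\big\{\|P_+\eta\|\le\varepsilon^2\big\}.
\]
The conditions on $P_+\eta$ in $\Gamma_1$ hold on some ball of radius $\varepsilon/4$. By nondegeneracy, the probabilities of both events are bounded below for large $N$. By \eqref{boot}, both events are contained in $G_{t_N+s}$. By \eqref{boot} and \eqref{onto}, the angle between the lines $\cc\phi^\omega(t_N+s)$ and $\cc\phi_0$ is at least $c\varepsilon$ on $\Gamma_1$ and at most $C\varepsilon^2$ on $\Gamma_2$. Hence, for any unit vector $f$, the line $\cc f$ makes an angle at least $c\varepsilon/4$ with all samples from one of the two events. Theorem \ref{main} now gives
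\[
1-\la f,\gamma_N^{(1)}(t_N+s)f\ra\ge\EE\Big(\one_{G_{t_N+s}}\big(1-\la f,[\phi^\omega(t_N+s)]^{(1)}f\ra\big)\Big)-CN^{-\kappa}\ge c(\varepsilon)>0,
\]
uniformly in $f$. This proves (b).

For (c), we have $m=0$ and $t_N=T_N$. Fix a sample for which $P_+\eta\to ZY$ and for which $\Gamma$ holds for all large $N$. By the Borel--Cantelli lemma this is almost every sample. Let $w(t)=h(t)-h_Z(t-T_N)$. Then
\[
w(0)=N^{-1/2}(1-P_+)\eta+N^{-1/2}(P_+\eta-ZY)+O(N^{-1}).
\]
By \eqref{semi}, $\|e^{t\cL}w(0)\|_{H^4}\le o(1)e^{\lambda'(t-T_N)}$ for $t\le T_N$. If $s_0$ is negative enough, both $h(t)$ and $h_Z(t-T_N)$ are $O(e^{\lambda'(t-T_N)})$ for $t\le T_N+s_0$. Put
\[
M=\sup_{0\le t\le T_N+s_0}e^{-\lambda'(t-T_N)}\|w(t)\|_{H^4}.
\]
Since $2\lambda'>\lambda$, Duhamel's formula gives $M\le o(1)+Ce^{\lambda's_0}M$. After decreasing $s_0$ we get $M\to0$. If $s<T^+(Z)$, continuous dependence on the data extends this to
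\[
\sup_{0\le t\le T_N+s}\|w(t)\|_{H^4}\to0 .
\]

Let $A_R$ be the event that $s<T^+(Z)$ and $\sup_{t\le s}\|U_Z(t)\|_{H^1}<R$. By dominated convergence,
\[
\EE\big(\one_{A_R\cap G_{T_N+s}}[\phi^\omega(T_N+s)]^{(\ell)}\big)\to\EE\big(\one_{A_R}[U_Z(s)]^{(\ell)}\big)
\]
in trace norm. By Theorem \ref{main}, the negative part of $\gamma_N^{(\ell)}(T_N+s)-\EE(\one_{A_R}[U_Z(s)]^{(\ell)})$ therefore tends to zero in trace norm. As $R\to\infty$, the events $A_R$ increase to $\{s<T^+(Z)\}$. So the negative part of the operator in (c) also tends to zero. Its trace is $\PP(T^+(Z)\le s)$, and (c) follows.\qed

\subsection{Proof of Theorem \ref{soliton}}
For the ground state, the spectrum of $\cL$ off the imaginary axis consists of two algebraically simple real eigenvalues $\pm\lambda$; see \cite{Sch} and \cite[Proposition 2.3]{DR}. Thus $P_+$ has rank one and Theorem \ref{life}(c) applies.

In \cite[Proposition 3.1, Remark 3.2 and Theorem 2]{DR}, Duyckaerts and Roudenko construct two solutions of $i\partial_tu=-\Delta u-|u|^2u$ that equal
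\[
e^{it}\big(Q\pm e^{-\lambda t}\mathcal Y_+\big)+O(e^{-2\lambda t})\qquad\text{as }t\to+\infty
\]
in every Sobolev space, where $\mathcal Y_+$ is the decaying eigenfunction. They prove that one of them has a finite negative time of existence, and that the other is global and scatters as $t\to-\infty$.

Apply the time reversal $u(t)\mapsto\overline{u(-t)}$ and use uniqueness in \eqref{Ua}. For a suitable sign of $Y$, these two solutions become $Q^\pm:=\|Q\|\,U_{\pm1}$, up to time translations and phases. By \eqref{std}, their maximal times of existence in $H^1$ and in $H^4$ agree. Uniqueness also shows that $U_a(s)$ equals $U_{\operatorname{sgn}a}(s+\lambda^{-1}\log|a|)$ up to a phase. Finally, $\operatorname{sgn}Z$ is uniform on $\{\pm1\}$ and independent of $|Z|$. The theorem now follows from Theorem \ref{life}(c).\qed

\appendix
\section{Projection onto the $N$-Particle Sector}
\begin{lemma}\label{llt}
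Let $\|u\|=1$, $1\le n\le N^{1/10}$ and $L\ge1$. Put $\hat y=\frac12(a(u)+a^*(u))$ and $F_L(y)=Le^{-2L^2y^2}$. For every unit vector $\xi\in\cF^{\le n}$, the number $I=d_N^2\|\cP_NW(\sqrt Nu)\xi\|^2$ satisfies
\[
I\le C\sqrt n,\qquad\big|I-\la\xi,F_L(\hat y)\xi\ra\big|\le C\big(n^2N^{-1/2}+n^{3/2}L^{-2}+e^{-cn}\big).
\]
\end{lemma}

\begin{proof}
Write $\cP_N=\frac1{2\pi}\int_{-\pi}^\pi e^{i\vartheta(\cN-N)}d\vartheta$ and substitute $\vartheta=s/\sqrt N$. With $g_s=\sqrt N(e^{i\vartheta}-1)u$, the Weyl relations give
\[
I=\frac{1+O(N^{-1})}{\sqrt{2\pi}}\int_{|s|\le\pi\sqrt N}e^{iN(\sin\vartheta-\vartheta)}\big\la\xi,W(g_s)e^{i\vartheta\cN}\xi\big\ra\,ds .
\]
Since $W(g)=e^{-\|g\|^2/2}e^{a^*(g)}e^{-a(g)}$, unit vectors $\xi,\xi'\in\cF^{\le n}$ satisfy
\[
|\la\xi,W(g)\xi'\ra|\le e^{-\|g\|^2/2+2\sqrt n\|g\|}\le e^{-\|g\|^2/4}\qquad\text{if }\|g\|\ge8\sqrt n .
\]
As $\|g_s\|\ge2|s|/\pi$, the region $|s|>13\sqrt n$ contributes $O(e^{-cn})$. This proves $I\le C\sqrt n$.

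For $|s|\le13\sqrt n$ we have $\|g_s-isu\|\le CnN^{-1/2}$. Each of the quantities
\[
N|\sin\vartheta-\vartheta|,\qquad\|(e^{i\vartheta\cN}-1)\xi\|,\qquad\|(W(g_s)-W(isu))\xi\|
\]
is then $O(n^{3/2}N^{-1/2})$. Also $W(isu)=e^{2is\hat y}$ and $1-e^{-s^2/2L^2}=O(nL^{-2})$. The tail bound above, now with $g=isu$, lets us extend the integral to $\rr$. Up to the stated error, $I$ therefore equals
\[
\frac1{\sqrt{2\pi}}\int_\rr e^{-s^2/2L^2}\la\xi,e^{2is\hat y}\xi\ra\,ds=\la\xi,F_L(\hat y)\xi\ra .\qedhere
\]
\end{proof}

\end{document}
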